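# Mixing for the hyperbolic $P(\Phi)_2$ model and Hörmander's hypoellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalized stochastic wave equation
$$\partial_t^2u+\gamma\partial_tu+(1-\Delta)u+{:}P'(u){:}=\sqrt{2\gamma}\,\xi$$
on a two-dimensional torus is exponentially mixing in $L^2$ of its Gibbs measure, for every polynomial $P$ of even degree at least four with positive leading coefficient. To our knowledge, only ergodicity was known. For even quartic $P$, the rate is uniform in the size of the torus exactly when the susceptibility stays bounded. We also prove that the equation remains mixing when friction and noise act on only five Fourier modes. The proofs extend to infinitely many dimensions the energy-level form of Hörmander's method that Albritton, Beekie, and Novack used for shear flows.

## 1. Introduction

The stochastic wave equation
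$$\partial_t^2u+\gamma\Gamma\partial_tu+(1-\Delta)u+{:}P'(u){:}=\sqrt{2\gamma}\,\Gamma\xi\quad\text{on }\mathbb T_L\times\mathbb R_+\tag{1.1}$$
models a nonlinear field in contact with a heat bath. Here $\mathbb T_L=(\mathbb R/L\mathbb Z)^2$ with $L\in\mathbb N$, $\xi$ is space-time white noise, and $\gamma>0$. The real polynomial $P$ has even degree $n\ge4$ and leading coefficient $a_n>0$, and the colons denote Wick ordering. The operator $\Gamma$ projects onto the Fourier modes coupled to the bath. It is either the identity or of finite rank.

When $\Gamma=\mathrm{Id}$, (1.1) is called the *hyperbolic $P(\Phi)_2$ model*, or the canonical stochastic quantization equation [24]. Gubinelli, Koch, Oh, and Tolomeo [12] constructed its global dynamics and showed that $z=(u,v)=(u,\partial_tu)$ preserves the Gibbs measure
$$\rho=\mu\otimes(\text{white noise}),\qquad d\mu\propto\exp\Big(-\int{:}P(u){:}\Big)\,d\mu^0,$$
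where $\mu^0$ is the Gaussian free field. We ask how quickly the stationary solution forgets its initial state, as measured by
$$\operatorname{Cor}_t(F,G)=\mathbb E\big[F(z(t))G(z(0))\big]-\rho(F)\rho(G).$$

The free case $P=0$, $\Gamma=\mathrm{Id}$ shows both the expected answer and the obstacle. A mode of frequency $\omega\ge1$ is a damped oscillator with exponents $\frac12\big(-\gamma\pm\sqrt{\gamma^2-4\omega^2}\big)$, so the rate is of order $\min(\gamma,\gamma^{-1})$. High modes relax at rate $\gamma/2$ and no faster. As a result, the transition probabilities are singular with respect to $\rho$ at all times. The total variation arguments that give a spectral gap for the parabolic $P(\Phi)_2$ model [28] are therefore unavailable.

Tolomeo [27] overcame the lack of smoothing and proved that $\rho$ is ergodic when $\Gamma=\mathrm{Id}$. As far as we know, it has remained open whether correlations decay at any rate, and whether ergodicity survives when $\Gamma$ has finite rank. We answer both questions.

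**Theorem 1.1 (Exponential mixing).** *Let $\Gamma=\mathrm{Id}$. There is $c>0$, depending only on $P$ and $L$, such that*
$$|\operatorname{Cor}_t(F,G)|\le2\exp\big(-c\min(\gamma,\gamma^{-1})\,t\big)\,\|F\|_{L^2(\rho)}\|G\|_{L^2(\rho)}\tag{1.2}$$
*for all $\gamma>0$, $t\ge0$, and $F,G\in L^2(\rho)$.*

**Theorem 1.2 (Uniformity in the volume).** *Let $\Gamma=\mathrm{Id}$ and $P(x)=a_4x^4+a_2x^2$ with $a_4>0$ and $a_2\in\mathbb R$. Let $\chi_L=L^{-2}\,\mathbb E_\mu(\int u)^2$ be the susceptibility. Then (1.2) holds with $c$ independent of $L$ if and only if $\sup_L\chi_L<\infty$.*

**Theorem 1.3 (Mixing from five modes).** *Suppose that $\Gamma$ has finite rank and that its range contains $1$, $\cos(2\pi x_i/L)$, and $\sin(2\pi x_i/L)$ for $i=1,2$. Then $\operatorname{Cor}_t(F,G)\to0$ as $t\to\infty$, for all $\gamma>0$ and $F,G\in L^2(\rho)$.*

**Remark 1.4 (Improvements).** These results go beyond the ergodic theorem of [27] in three respects.

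- Ergodicity is replaced by an $L^2$ spectral gap, with no smallness or convexity assumption on $P$.
- In the quartic case the gap is uniform in the volume up to the critical point, as defined by the susceptibility. Estimate (1.2) then passes to every limit in law as $L\to\infty$. See [21] for the dynamics on the plane.
- In Theorem 1.3, all but finitely many modes feel neither noise nor friction. The theorem fails for quadratic $P$, so it is the nonlinearity that mixes these modes.

**Remark 1.5 (Scope).** For every $P$, the proof bounds the constant $c$ from below by the spectral gap of the parabolic lattice dynamics, capped at $1$, times a constant independent of $L$. See (5.1). Our statements concern initial laws that are absolutely continuous with respect to $\rho$, so they do not contain the conditional uniqueness theorem of [27]. We obtain no rate in Theorem 1.3, and we do not treat three dimensions.

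### Sketch

Let $f(t)=\mathbb E[F(z(t))\mid z(0)]$, and let $U$ be the potential energy. Formally,
$$X_0f=-\gamma Y^*Yf,\qquad X_0=\partial_t-A,\quad A=v\cdot\nabla_u-\nabla U\cdot\nabla_v,\quad Y=\Gamma\nabla_v.$$
The energy identity in $L^2(\rho)$ is
$$\|f(t)\|^2+2\gamma\int_0^t\|Yf\|^2\,ds=\|F\|^2.\tag{1.3}$$
It controls no derivative in $u$.

We follow the scheme by which Albritton, Beekie, and Novack [3], building on Hörmander [17] and on [2], derived enhanced dissipation for shear flows. The energy identity bounds $Yf$. The equation then bounds $X_0f$ in the dual norm
$$\|X_0f\|_*=\inf\{\|G\|_{L^2}:X_0f=-Y^*G\}.$$
From these two bounds alone, one recovers the missing directions through brackets, with constants that are controlled in a singular limit. In [3] the singular parameter is the diffusivity. Here it is the spacing $\varepsilon$ of a lattice approximation $\rho_\varepsilon=\mu_\varepsilon\otimes N(0,\mathrm{Id})$, and the number of variables diverges.

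Let $\lambda_\varepsilon$ be the largest $\lambda\le1$ for which $\lambda\operatorname{Var}_{\mu_\varepsilon}b\le\|\nabla b\|^2$ holds for all $b$.

**Proposition 1.6 (Hörmander inequality).** *Let $\Gamma=\mathrm{Id}$. If $f\in L^2((0,1)\times\rho_\varepsilon)$ has mean zero at almost every time, then*
$$\lambda_\varepsilon^{1/2}\,\|t(1-t)f\|_{L^2}\le C\big(\|Yf\|_{L^2}+\|X_0f\|_*\big),$$
*where $C$ depends on $P$ but not on $\varepsilon$ or $L$.*

As in [3], decay follows by iterating over time intervals of fixed length. For $\Gamma$ of finite rank we prove a qualitative counterpart directly in the continuum.

**Proposition 1.7 (Liouville property).** *Let $\Gamma$ be as in Theorem 1.3. If $f\in L^\infty((0,1)\times\rho)$ satisfies $Yf=0$ and $X_0f=0$ weakly, then $f$ depends only on $t$.*

### Sample bracket computations

Write $\partial_{(h,h')}$ for the derivative in the direction $(h,h')$ of phase space. Formally,
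$$[\partial_{(0,h)},A]=\partial_{(h,0)},\qquad(\operatorname{ad}\partial_{(h,0)})^{n-1}A=-n!\,a_n\,\partial_{(0,h^{n-1})}.$$
The first identity passes from velocities to positions, which suffices when $\Gamma=\mathrm{Id}$. The second creates new Fourier modes.

The intermediate brackets are singular. For example, $[\partial_{(h,0)},A]$ moves $v$ in the direction $-(1-\Delta+{:}P''(u){:})h$. This direction is not in $L^2(\mathbb T_L)$, the Cameron–Martin space of white noise.

Like [17, 3], we therefore use finite translations and a mollification adapted to their size. Conjugating $A$ by the translation $u\mapsto u+sh$ gives
$$-na_n\,s^{n-1}\,\partial_{(0,h^{n-1})}+O(s^{n-2}).$$
After mollification at frequency $M$, the remainder costs only a power of $\log M$. We send $s$ and $M$ to infinity together.

### Further difficulties

The first bracket also leaves a remainder, which involves the Hessian of a test function. Controlling it is the main step. Because of the Wick counterterms, the pointwise lower bound for $\nabla^2U_\varepsilon$ diverges as $\varepsilon\to0$.

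We show that, on each unit square, the negative part of $\nabla^2U_\varepsilon$ is bounded by a power of the *logarithm* of certain local norms of the field. The parabolic dynamics brings these norms down from infinity. Hence the time integral of the negative part has all exponential moments, uniformly in the initial state. The Feynman–Kac formula converts this into a form bound that is uniform in $\varepsilon$ and $L$.

### Comparison with hypocoercivity

The $L^2$ method of Dolbeault, Mouhot, and Schmeiser [8] and the space-time Poincaré inequality of Cao, Lu, and Wang [6] give dimension-free rates when the Hessian of the potential is bounded below. With the pointwise bound available here, those rates vanish as $\varepsilon\to0$. Infinite-dimensional versions such as [9] treat potentials that need no renormalization.

Once the Hessian inequality of Proposition 4.1 is known, our proof of Proposition 1.6 uses the auxiliary function of [8] and the dimension-free estimates of [6]. The new ingredients are Proposition 4.1 and the higher bracket argument.

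### Existing literature

*1. Stochastic wave equations.* The local theory in two dimensions is due to Gubinelli, Koch, and Oh [11]. Before [27], unique ergodicity was proved for less singular equations in [26]. Rey-Bellet and Thomas [22] constructed a one-dimensional nonlinear wave equation coupled to finitely many heat baths.

*2. Parabolic stochastic quantization.* We use the decomposition of Da Prato and Debussche [7] and a simple form of the a priori estimates of Mourrat–Weber [19] and Tsatsoulis–Weber [28]. The latter authors proved a spectral gap on the torus, and Proposition 4.5 is a lattice version of that result. Kunick and Tsatsoulis [18] proved gradient estimates for the quartic model. Theorem 1.2 relies on the log-Sobolev inequality of Bauerschmidt and Dagallier [5]. Lemma 4.2 applies Nelson's truncation idea [20] to the Hessian.

*3. Degenerate noise.* The theory of Hairer and Mattingly [15] uses dissipation of the unforced high modes, which is absent in Theorem 1.3. Generating modes by large translations is an idea from control theory [1, 10]. Here it must be applied to functions that are merely measurable.

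## 2. Preliminaries

Implicit constants depend only on $P$ unless we say otherwise. Unlabelled norms and inner products are those of $L^2$ of the Gibbs measure in use. Matrices carry the Hilbert–Schmidt norm.

**Definition 2.1 (Wick ordering).** For a polynomial $Q$ and $\sigma\ge0$, let $Q_\sigma=\exp(-\frac\sigma2\partial_x^2)Q$ and $\operatorname{He}_a(x;\sigma)=(x^a)_\sigma$.

Taylor's formula gives
$$Q_\sigma(x+w)=\sum_{a\ge0}\frac1{a!}\,Q^{(a)}(w)\operatorname{He}_a(x;\sigma).\tag{2.1}$$
If $Q$ has even degree $d\ge2$ and positive leading coefficient, Young's inequality gives
$$Q_\sigma(x)\ge c_Q\,x^d-C_Q(1+\sigma)^{d/2}.\tag{2.2}$$

Let $(e_k)_{k\in\mathbb Z^2}$ be the real orthonormal Fourier basis, with $(1-\Delta)e_k=\omega_k^2e_k$. Let $u_k,v_k$ be the corresponding coordinates. Under $\rho^0=\mu^0\otimes(\text{white noise})$, they are independent centered Gaussians of variances $\omega_k^{-2}$ and $1$.

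Let $S_M$ be the projection onto $|k|_\infty\le M$, and let $\sigma^M=O(\log M)$ be the variance of $S_Mu(x)$. For a function $\mathcal W$ of $u$, write $\mathcal W^M=\mathbb E_{\mu^0}[\mathcal W\mid S_Mu]$. We use two classical facts [25, 7, 11].

**(F1)** For $p<\infty$ and $\beta>0$, $\operatorname{He}_a(S_Mu;\sigma^M)$ converges in $L^p(\mu^0;W^{-\beta,\infty})$ to a limit ${:}u^a{:}$. If $\mathcal W=\int{:}u^a{:}\,h$ with $h$ smooth, then $\mathcal W^M=\int\operatorname{He}_a(S_Mu;\sigma^M)h$ and $\|\mathcal W-\mathcal W^M\|_{L^2(\mu^0)}\lesssim_{a,h,L}M^{-1/2}$.

**(F2)** A Gaussian polynomial $\mathcal W$ of degree at most $n$ satisfies $\|\mathcal W\|_{L^p}\le p^{n/2}\|\mathcal W\|_{L^2}$ for $p\ge2$. If moreover
$$\mathcal W^K\ge-C_0(\log K)^{C_0},\qquad\|\mathcal W-\mathcal W^K\|_{L^2(\mu^0)}\le C_0K^{-1/4}\qquad\text{for all }K\ge3,$$
then $\int e^{-\mathcal W}d\mu^0\le C(C_0,n)$. This is Nelson's estimate.

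In particular, $V=\int{:}P(u){:}$ satisfies $e^{-V}\in L^p(\mu^0)$ for all $p<\infty$, and $\rho$ is equivalent to $\rho^0$. Set
$$\partial_kU=\omega_k^2u_k+\int{:}P'(u){:}\,e_k,\qquad A=\sum_k\big(v_k\partial_{u_k}-\partial_kU\,\partial_{v_k}\big).$$
Let $\mathcal C$ be the space of smooth functions of finitely many coordinates whose derivatives of all orders grow at most polynomially. Then $A$ maps $\mathcal C$ into $L^p(\rho)$ for all $p<\infty$.

**Definition 2.2 (Gibbs solutions).** Define $\gamma_k$ by $\gamma\Gamma e_k=\gamma_ke_k$. A Gibbs solution of (1.1) is a process with continuous coordinates such that $z(t)$ has law $\rho$ for each $t$ and
$$du_k=v_k\,dt,\qquad dv_k=-(\partial_kU+\gamma_kv_k)\,dt+\sqrt{2\gamma_k}\,dW_k.$$
Here the $W_k$ are independent Brownian motions, independent of $z(0)$.

**Definition 2.3 (Lattice model).** Let $\varepsilon=2^{-J}$ with $J\ge2$. Let $E_\varepsilon$ be the space of functions that are constant on dyadic squares of side $\varepsilon$, with the inner product of $L^2(\mathbb T_L)$. Let $\Delta_\varepsilon$ be the five-point Laplacian. Let $\mu_\varepsilon^0$ be the centered Gaussian measure with covariance $(1-\Delta_\varepsilon)^{-1}$, and let $\sigma$ be its pointwise variance. Set
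$$U_\varepsilon(u)=\frac12\int u(1-\Delta_\varepsilon)u+\int P_\sigma(u),\qquad d\mu_\varepsilon\propto e^{-U_\varepsilon}du.$$
The lattice dynamics is
$$du=v\,dt,\qquad dv=-(\nabla U_\varepsilon+\gamma\Gamma v)\,dt+\sqrt{2\gamma}\,\Gamma\,dW,$$
started from its invariant measure $\rho_\varepsilon=\mu_\varepsilon\otimes N(0,\mathrm{Id})$.

On the lattice, the coordinates $u_k,v_k$ and a finite rank $\Gamma$ are defined using the samples $e_k^\varepsilon$ of $e_k$ at the centers of the squares. Any finitely many of these are orthonormal eigenfunctions of $\Delta_\varepsilon$ once $\varepsilon$ is small. We quote two more results.

**(F3)** (Lattice approximation [13, 14].) Fix $L$. Under $\mu_\varepsilon$, any finite family of variables $\int Q_\sigma(u)e_k^\varepsilon$, with $Q$ a polynomial, converges in law and with all moments to the family $\int{:}Q(u){:}\,e_k$ under $\mu$.

**(F4)** ([5, Theorem 1.1].) Let $P=a_4x^4+a_2x^2$. If $L^{-2}\mathbb E_{\mu_\varepsilon}(\int u)^2\le\bar\chi$, then $\mu_\varepsilon$ satisfies a log-Sobolev inequality with a constant depending only on $a_4,a_2,\bar\chi$. In particular, $\lambda_\varepsilon\ge c(a_4,a_2,\bar\chi)>0$. (In two dimensions, the counterterm of [5] agrees with Wick ordering up to a uniformly bounded shift of the mass, in which their estimates are locally uniform.)

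On the lattice, $C_c^\infty$ is a core for the generator $A-\gamma Y^*Y$, by the argument of [16, Section 5.2]. Indeed, suppose $g\in L^2(\rho_\varepsilon)$ solves $(1+A+\gamma Y^*Y)g=0$ in distributions. Let $\psi$ be a cutoff function of $(U_\varepsilon+|v|^2/2)/R$, so that $A\psi=0$. Testing with $\psi^2g$, which Friedrichs' commutator lemma justifies, gives $\|\psi g\|^2\le\gamma\|gY\psi\|^2$. The right side tends to zero as $R\to\infty$, so $g=0$.

Consequently, on the lattice, $f(t)=\mathbb E[F(z(t))\mid z(0)]$ satisfies (1.3) and
$$\frac d{dt}\langle f,\Phi\rangle=-\langle f,A\Phi\rangle-\gamma\langle Yf,Y\Phi\rangle,\qquad\Phi\in\mathcal C.\tag{2.3}$$

**Proposition 2.4 (Continuum limit).** *A Gibbs solution exists and is unique in law. Every finite family of coordinates of the lattice dynamics converges to it in law as $\varepsilon\to0$. For $F\in L^2(\rho)$, the function $f(t)=\mathbb E[F(z(t))\mid z(0)]$ has a weak derivative $Yf$, satisfies (2.3), and obeys*
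$$2\gamma\int_0^\infty\|Yf\|^2\,dt\le\|F\|^2.\tag{2.4}$$

The proof is in Appendix A. It also identifies the Gibbs solution with the solution studied in [12, 27].

We next introduce local norms on the lattice. The letter $B$ always denotes a unit square with integer corners. The discrete norms $H^1(B)$ and $W^{1,1}(B)$ use only the edges inside $B$.

**Definition 2.5 (Besov norms).** Let $\kappa=n^{-2}$ and $\alpha=\kappa/(4n)$. For $g\in E_\varepsilon$, set
$$\|g\|_B=\max_Q\ \ell(Q)^\kappa\,|\operatorname{avg}_Qg|,$$
where $Q\subset B$ ranges over dyadic squares of side $\ell(Q)\ge\varepsilon$.

For $0\le j\le J$, let $\Pi_j$ average over dyadic squares of side $2^{-j}$. Let $\sigma_j$ be the variance of $\Pi_jZ(x)$ for $Z\sim\mu_\varepsilon^0$, so that $\sigma_J=\sigma$. For $Z\in E_\varepsilon$, set $Z_j^a=\operatorname{He}_a(\Pi_jZ;\sigma_j)$ and
$$\mathcal Z_B=2+\max_{1\le a<n}\ \max_{0\le j\le J}\Big(\|Z_J^a\|_B+2^{\alpha j}\|Z_J^a-Z_j^a\|_B\Big).$$

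**Lemma 2.6 (Duality and products).** *For functions in $E_\varepsilon$ and $l\le n$,*
$$\Big|\int_Bgh\Big|\lesssim\|g\|_B\,\|h\|_{L^1(B)}^{1-\kappa}\|h\|_{W^{1,1}(B)}^\kappa,\qquad\|h_1\cdots h_l\|_{W^{1,1}(B)}\lesssim\prod_i\|h_i\|_{H^1(B)}.$$

*Proof.* Write
$$\int_Bgh=\int_B\Pi_0g\,\Pi_0h+\sum_{j<J}\int_B\Pi_{j+1}g\,(\Pi_{j+1}h-\Pi_jh).$$
We have $|\Pi_jg|\le2^{\kappa j}\|g\|_B$ on $B$. The discrete $L^1$ Poincaré inequality gives
$$\|\Pi_{j+1}h-\Pi_jh\|_{L^1(B)}\lesssim\min\big(\|h\|_{L^1(B)},\,2^{-j}\|h\|_{W^{1,1}(B)}\big).$$
Summing in $j$ proves the first estimate. The second follows from the discrete Leibniz rule, Hölder's inequality, and the embedding $H^1(B)\subset L^p(B)$ for $p<\infty$. ∎

**Lemma 2.7 (Gaussian estimates).** *We have $\sigma_j\lesssim1+j$. If $Z\sim\mu^0_\varepsilon$, then $\|\mathcal Z_B\|_{L^p}\lesssim p^{n/2}$ for all $p\ge1$.*

*Proof.* Let $\mathcal G$ be the kernel of $(1-\Delta_\varepsilon)^{-1}$, and let $d$ be the torus distance between $x,y\in B$. The standard Green function bounds, uniform in $\varepsilon$ and $L$, are
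$$|\mathcal G|\lesssim\log\big(2+(d+\varepsilon)^{-1}\big),\qquad|\nabla_\varepsilon\mathcal G|\lesssim(d+\varepsilon)^{-1}.$$
The first gives the bound on $\sigma_j$.

Let $\mathcal G'$ be obtained by applying $\Pi_j$ to $\mathcal G$ in one or both variables, and let $\theta=\kappa/n$. Use the gradient bound when $d\ge10\cdot2^{-j}$, and the logarithmic bound otherwise. This gives
$$|\mathcal G|+|\mathcal G'|\lesssim d^{-\theta},\qquad|\mathcal G-\mathcal G'|\lesssim2^{-j\theta}d^{-2\theta}.$$
For jointly Gaussian centered $X,X'$, the covariance of their $a$-th Wick powers is $a!\,(\mathbb EXX')^a$. Hence, for $1\le a<n$,
$$\mathbb E|\operatorname{avg}_QZ_J^a|^2\lesssim\ell(Q)^{-\kappa},\qquad\mathbb E|\operatorname{avg}_Q(Z_J^a-Z_j^a)|^2\lesssim2^{-4\alpha j}\ell(Q)^{-\kappa}.$$
By (F2), the $L^p$ norm of $2^{\alpha j}\ell(Q)^\kappa\operatorname{avg}_Q(Z_J^a-Z_j^a)$ is at most $Cp^{n/2}2^{-\alpha j}\ell(Q)^{\kappa/2}$. There are $\ell^{-2}$ squares of side $\ell$, so for $p\ge8/\kappa$ the $p$-th powers can be summed over $j$ and $Q$. The same summation handles $Z_J^a$. Smaller $p$ follow from Hölder's inequality. ∎

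## 3. Bracket inequalities

We begin with the first bracket, on the lattice. Let $\Delta_\mu=-\nabla^*\nabla$ be the generator of the parabolic dynamics
$$d\varphi=-\nabla U_\varepsilon(\varphi)\,dt+\sqrt2\,dW.\tag{3.1}$$
It is self-adjoint on $L^2(\mu_\varepsilon)$ with core $C_c^\infty(E_\varepsilon)$ [4]. In Section 4, independently of this section, we prove that $\lambda_\varepsilon>0$ and that
$$\|\nabla^2b\|^2\le2\|\Delta_\mu b\|^2+C\|\nabla b\|^2.$$
Together these give
$$\|\nabla b\|+\|\nabla^2b\|\lesssim\lambda_\varepsilon^{-1/2}\|\Delta_\mu b\|,\qquad b\in D(\Delta_\mu).\tag{3.2}$$

*Proof of Proposition 1.6.* Suppose $X_0f=-Y^*G$. This means that (2.3) holds with $G$ in place of $\gamma Yf$. Set $\delta=\|Yf\|_{L^2}+\|G\|_{L^2}$.

*Step 1. Velocity averages.* Let $g$ and $m$ be the averages of $f$ and $vf$ over $v$. The Gaussian Poincaré inequality and Gaussian integration by parts give
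$$\|f-g\|\le\|Yf\|,\qquad\|m\|\le\|Yf\|.$$
Let $q(t)$ be the mean zero function with $\langle\nabla q,\nabla b\rangle=\langle m,\nabla b\rangle$ for all $b\in H^1(\mu_\varepsilon)$. Then
$$\lambda_\varepsilon^{1/2}\|q\|\le\|\nabla q\|\le\|Yf\|.$$
Testing the equation with $b=b(u)$ gives
$$\frac d{dt}\langle g,b\rangle=-\langle\nabla q,\nabla b\rangle.\tag{3.3}$$

*Step 2. The bracket.* For $b\in C_c^\infty(E_\varepsilon)$, the adjoint form of $[Y,A]=\nabla_u$ reads
$$A(v\cdot\nabla b)=\Delta_\mu b+Y^*(\nabla^2b\,v).$$
Testing with $v\cdot\nabla b$ therefore gives
$$\frac d{dt}\langle q,-\Delta_\mu b\rangle=\langle g,-\Delta_\mu b\rangle-\langle Yf,\nabla^2b\,v\rangle-\langle G,\nabla b\rangle.$$
We have $\|\nabla^2b\,v\|=\|\nabla^2b\|$, and the functions $\Delta_\mu b$ are dense among functions of mean zero. By (3.2),
$$\partial_tq=g+r,\qquad\|r\|_{L^2}\lesssim\lambda_\varepsilon^{-1/2}\delta.\tag{3.4}$$

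*Step 3. Duality.* After mollifying in time and passing to the limit, (3.3) and (3.4) yield
$$\frac d{dt}\langle q,g\rangle=\|g\|^2+\langle r,g\rangle-\|\nabla q\|^2,$$
with a right side in $L^1(0,1)$. Integrate against $\eta=t^2(1-t)^2$, which satisfies $|\eta'|\le2\sqrt\eta$. We obtain
$$\|\sqrt\eta\,g\|_{L^2}^2\lesssim\lambda_\varepsilon^{-1/2}\delta\,\|\sqrt\eta\,g\|_{L^2}+\delta^2.$$
Hence $\|\sqrt\eta\,g\|_{L^2}\lesssim\lambda_\varepsilon^{-1/2}\delta$. Since $\|f-g\|_{L^2}\le\delta$, the proposition follows. ∎

We now turn to the higher brackets, in the continuum. For the rest of this section, $h$ is a trigonometric polynomial, and constants may depend on $L$, $h$, and the test function. A *test function* is a finite sum of products $\eta(t)\Phi(z)$ with $\eta\in C_c^\infty(0,1)$ and $\Phi\in\mathcal C$. Double integrals are taken against $dt\,d\rho$.

For a pair $\zeta=(h,h')$ of trigonometric polynomials, set
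$$\partial_\zeta^*=-\partial_\zeta+\sum_k(h_k\,\partial_kU+h'_kv_k).$$
Call $\zeta$ an *invariant direction* of $f$ if, for every $s\in\mathbb R$, we have $f(t,z+s\zeta)=f(t,z)$ almost everywhere. These translations preserve null sets, so the invariant directions form a vector space.

**Lemma 3.1 (Weak derivatives).** *If $f$ is bounded and $\iint f\,\partial_\zeta^*\Psi=0$ for all test functions $\Psi$, then $\zeta$ is an invariant direction of $f$.*

*Proof.* Let $\zeta\ne0$. Write $z=y\zeta+z'$, where $y$ is a linear function of finitely many coordinates and is independent of $z'$ under $\rho^0$.

Each $V^M$ is a polynomial in $y$ of degree at most $n$. Along a subsequence these converge almost everywhere, so their coefficients converge for almost every $z'$. Thus $\rho$ has a smooth positive conditional density $\pi(y\mid z')$, and $\partial_\zeta^*\Psi=-\pi^{-1}\partial_y(\pi\Psi)$.

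Take $\Psi=\psi(y)\Psi'(t,z')$, with $\psi$ in a countable dense subset of $C_c^\infty(\mathbb R)$. For almost every $(t,z')$ we get $\int f\,\partial_y(\pi\psi)\,dy=0$ for all $\psi$. So $f$ is constant in $y$. ∎

Define $R_s$ by the change of variables formula
$$\int G(z)\,d\rho=\int G(z+s\zeta)\,e^{-R_s(z)}\,d\rho.$$
For $\zeta=(0,h)$, we have $R_s=s\int vh+\frac12s^2\int h^2$. For $\zeta=(h,0)$, the Cameron–Martin formula and (2.1) give
$$R_s=s\int u(1-\Delta)h+\frac{s^2}2\|h\|_{H^1}^2+V(u+sh)-V(u)=\sum_{a=0}^{n-1}\int{:}u^a{:}\,h_{a,s}.$$
Each $h_{a,s}$ is a polynomial in $s$, of degree at most $n-a$, whose coefficients are trigonometric polynomials. As $s\to\infty$,
$$h_{1,s}=na_n\,s^{n-1}h^{n-1}+O(s^{n-2}),\qquad h_{a,s}=O(s^{n-2})\quad(a\ge2).\tag{3.5}$$

**Lemma 3.2 (Mollification estimates).** *Let $\zeta=(h,0)$ and $M=\lceil\exp(s^{1/n})\rceil$. As $s\to\infty$, the following limits hold in $L^2(\rho)$:*
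$$e^{R_s^M-R_s}\to1,\qquad s^{1-n}\partial_{u_k}R_s\to na_n\int h^{n-1}e_k,\qquad s^{1-n}AR_s^M\to na_n\int h^{n-1}v.$$

*Proof.* The second limit follows from (3.5) and (F1).

For the third, write
$$AR_s^M=\sum_{a=1}^{n-1}a\int\operatorname{He}_{a-1}(S_Mu;\sigma^M)\,h_{a,s}\,S_Mv.$$
Integrate first over the white noise $v$, and then use $d\mu/d\mu^0\in L^2(\mu^0)$. The terms with $a\ge2$ have norm at most $Cs^{n-2}(\log M)^{n/2}\lesssim s^{n-3/2}$. By (3.5), the term $a=1$ gives the limit.

For the first limit, (F1) gives $\|R_s-R_s^M\|_{L^2(\mu^0)}\lesssim s^nM^{-1/2}\to0$. It therefore suffices to bound $e^{R_s^M-R_s}$ in $L^4(\mu)$. We apply (F2) to $\mathcal W=V+4(R_s-R_s^M)$. Since $s\le(\log M)^n$,
$$\|\mathcal W-\mathcal W^K\|_{L^2(\mu^0)}\lesssim K^{-1/2}+s^n\max(K,M)^{-1/2}\lesssim K^{-1/4}.$$
By (2.2),
$$V^K\ge c\|S_Ku\|_{L^n}^n-C(\log K)^{n/2}.$$
If $K\le M$, then $\mathcal W^K=V^K$. If $K>M$, the uniform boundedness of square Fourier projections on $L^n$ gives
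$$|R_s^K|+|R_s^M|\lesssim(\log K)^{n^2}\big(\|S_Ku\|_{L^n}+\log K\big)^{n-1}.$$
In both cases, Young's inequality gives $\mathcal W^K\ge-C(\log K)^C$, uniformly in $s$. Now (F2) applies. ∎

**Lemma 3.3 (Brackets by finite translations).** *Let $f$ be bounded with $X_0f=0$ weakly.*

1. *If $(0,h)$ is an invariant direction of $f$, so is $(h,0)$.*
2. *If $(h,0)$ is an invariant direction of $f$, so is $(0,h^{n-1})$.*

*Proof.* Let $\zeta$ be the given direction, and write
$$\{\Phi,R\}=\sum_k\big(\partial_{u_k}\Phi\,\partial_{v_k}R-\partial_{v_k}\Phi\,\partial_{u_k}R\big).$$
Test $X_0f=0$ with $\Phi(t,z-s\zeta)$, translate by $s\zeta$, and use the invariance of $f$. This gives
$$\iint f\,e^{-R_s}\big(X_0\Phi-\{\Phi,R_s\}\big)=0.$$

Set $\widetilde R=R_s$ in case 1, and $\widetilde R=R_s^M$ in case 2, with $M$ as in Lemma 3.2. Then $\widetilde R$ is a polynomial in finitely many coordinates. Also $\{\widetilde R,R_s\}=0$, because both functions depend only on $v$ or both only on $u$.

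Take $\Phi=\Psi e^{\widetilde R}$, where $\Psi$ is a test function. This choice is justified by a cutoff in finitely many coordinates and dominated convergence, since $e^{\widetilde R-R_s}\in L^2(\rho)$. We obtain
$$\iint f\,e^{\widetilde R-R_s}\big(X_0\Psi-\{\Psi,R_s\}-\Psi A\widetilde R\big)=0.\tag{3.6}$$

In case 1, the exponential equals $1$ and the parenthesis equals $X_0\Psi+s\,\partial^*_{(h,0)}\Psi$. Hence $\iint f\,\partial^*_{(h,0)}\Psi=0$.

In case 2, divide (3.6) by $s^{n-1}$ and let $s\to\infty$. By Lemma 3.2, the exponential tends to $1$ in $L^2$, and the rescaled parenthesis tends to $-na_n\,\partial^*_{(0,h^{n-1})}\Psi$ in $L^2$. Since $f$ is bounded, $\iint f\,\partial^*_{(0,h^{n-1})}\Psi=0$.

Lemma 3.1 concludes both cases. ∎

*Proof of Proposition 1.7.* Let $\mathcal A$ be the space of trigonometric polynomials $h$ for which $(0,h)$ is an invariant direction. By Lemma 3.1, it contains the range of $\Gamma$.

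By Lemma 3.3, $\mathcal A$ is closed under $h\mapsto h^{n-1}$. By polarization, it is closed under products of $n-1$ factors. Since $1\in\mathcal A$ and $n-1\ge3$, it is an algebra. It contains the first harmonics, and hence every trigonometric polynomial.

By Lemma 3.3 again, every coordinate direction is invariant. For almost every $t$, the function $f(t)$ is therefore measurable with respect to the completed tail $\sigma$-field of the product measure $\rho^0$. By Kolmogorov's zero-one law, it is constant. ∎

## 4. Hessian inequality

We now prove the two lattice estimates used in (3.2).

**Proposition 4.1 (Hessian inequality).** *There is $C$, depending only on $P$, such that*
$$\|\nabla^2b\|^2\le2\|\Delta_\mu b\|^2+C\|\nabla b\|^2$$
*for all $\varepsilon$, $L$, and $b\in D(\Delta_\mu)$.*

For $u\in E_\varepsilon$, let $K_B(u)$ be the least $K\ge0$ such that
$$\|h\|_{H^1(B)}^2+\int_BP''_\sigma(u)\,h^2\ge-K\|h\|^2_{L^2(B)}\qquad\text{for all }h\in E_\varepsilon.$$
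For fixed $\varepsilon$, the function $K_B$ is continuous and, by (2.2), bounded. Discarding the edges that cross the boundaries of unit squares gives
$$\nabla^2U_\varepsilon(u)[h,h]\ge-\sum_BK_B(u)\,\|h\|_{L^2(B)}^2.\tag{4.1}$$
For $w\in E_\varepsilon$, set
$$\mathcal E_B=1+\|w\|_{H^1(B)}^2+\|w\|_{L^n(B)}^n.$$

**Lemma 4.2 (Logarithmic bound).** *For all $Z,w\in E_\varepsilon$,*
$$K_B(Z+w)\lesssim\big(\log(\mathcal Z_B\,\mathcal E_B)\big)^{n/2}.$$

*Proof.* By (2.1), for each $0\le j\le J$,
$$P''_\sigma(Z+w)=P''_{\sigma_j}(\Pi_jZ+w)+\sum_{a=1}^{n-2}\frac1{a!}\,P^{(a+2)}(w)\,(Z_J^a-Z_j^a).$$
By (2.2) and Lemma 2.7, the first term is at least $-C(1+j)^{n/2}$ pointwise. By Lemma 2.6, the integral of the sum against $h^2$ over $B$ has absolute value at most
$$C_1\,2^{-\alpha j}\,\mathcal Z_B\,\mathcal E_B^{n/2}\,\|h\|_{H^1(B)}^2.$$
Let $j_0\ge0$ be the least integer with $C_12^{-\alpha j_0}\mathcal Z_B\mathcal E_B^{n/2}\le1$, and take $j=\min(j_0,J)$. If $j=j_0$, the sum is absorbed by $\|h\|_{H^1(B)}^2$. If $j=J$, it vanishes. In both cases $1+j\lesssim\log(\mathcal Z_B\mathcal E_B)$, which proves the lemma. ∎

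Let $\varphi$ solve (3.1) from an arbitrary deterministic point. Let $Z$ be the *stationary* solution of
$$dZ=-(1-\Delta_\varepsilon)Z\,dt+\sqrt2\,dW$$
with the same noise. Then $w=\varphi-Z$ solves
$$\partial_tw+(1-\Delta_\varepsilon)w+P'(w)=-\sum_{a=1}^{n-1}\frac1{a!}\,P^{(a+1)}(w)\,Z_J^a.\tag{4.2}$$

**Lemma 4.3 (Coming down from infinity).** *For each unit square $B_0$ there is a random variable $D\ge1$, depending on $Z$ but not on $\varphi(0)$, such that $\|D\|_{L^p}\lesssim p^{n^2}$ for $p\ge1$ and*
$$\|w(1)\|_{L^2(B_0)}^2+\int_0^1\big(t^2\mathcal E_{B_0}+\mathcal Z_{B_0}\big)\,dt\lesssim D.$$

*Proof. Step 1. Weighted energy estimate.* Let $\varrho\in E_\varepsilon$ take the value $\exp(-\delta_0\operatorname{dist}(x,B_0))$ at each lattice center $x$, and let $\varrho_B=\max_B\varrho$. For a small absolute constant $\delta_0$, summation by parts gives
$$\int\varrho w(1-\Delta_\varepsilon)w\gtrsim\sum_B\varrho_B\|w\|^2_{H^1(B)}.$$
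Also $\sum_B\varrho_B\lesssim1$ and $P'(w)w\ge cw^n-C$.

Test (4.2) with $\varrho w$. The right side is a combination of terms $\int_BZ_J^a\varrho w^l$ with $1\le l\le n-1$. For these,
$$\|\varrho w^l\|_{L^1(B)}\lesssim\varrho_B\,\mathcal E_B^{1-1/n},\qquad\|\varrho w^l\|_{W^{1,1}(B)}\lesssim\varrho_B\,\mathcal E_B^{n/2}.$$
Since $\kappa=n^{-2}$, Lemma 2.6 bounds each term by $C\varrho_B\mathcal Z_B\mathcal E_B^{1-1/(2n)}$. With $y=\int\varrho w^2$, Young's inequality gives
$$y'+c\sum_B\varrho_B\mathcal E_B\le C\sum_B\varrho_B\mathcal Z_B^{2n}.\tag{4.3}$$

*Step 2. Removing the initial data.* Set
$$D=\int_0^1\sum_B\varrho_B\mathcal Z_B^{2n}\,dt.$$
Its moment bounds follow from Minkowski's inequality, stationarity, and Lemma 2.7.

Since $n\ge4$, we have $y^2\lesssim\int\varrho w^4\lesssim\sum_B\varrho_B\mathcal E_B$. So (4.3) implies $y'+cy^2\le C\sum_B\varrho_B\mathcal Z_B^{2n}$. By comparison,
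$$y(t)\le(ct)^{-1}+CD\qquad\text{for }0<t\le1.$$
Finally, multiply (4.3) by $t^2$ and integrate:
$$y(1)+c\int_0^1t^2\mathcal E_{B_0}\,dt\le CD+2\int_0^1ty\,dt\lesssim D.$$
Since also $\int_0^1\mathcal Z_{B_0}\,dt\le D$, the lemma follows. ∎

**Corollary 4.4 (Exponential moments).** *For every $p>0$ there is $C(P,p)$ such that*
$$\mathbb E\exp\Big(p\int_0^1K_B(\varphi(t))\,dt\Big)\le C(P,p)$$
*for all $\varepsilon$, $L$, $B$, and $\varphi(0)$.*

*Proof.* Let $\theta=1/(2n^2)$. Since $\mathcal Z_B\mathcal E_B\le t^{-2}(\mathcal Z_B+t^2\mathcal E_B)^2$, Lemma 4.2 gives
$$K_B(\varphi(t))\lesssim t^{-\theta}\big(\mathcal Z_B+t^2\mathcal E_B\big)^\theta.$$
By Hölder's inequality and Lemma 4.3, $\int_0^1K_B\,dt\lesssim D^\theta$. Moreover $\|D^\theta\|_{L^r}\lesssim\sqrt r$ for all $r\ge1$. So $D^\theta$ is sub-Gaussian, with a constant depending only on $P$. ∎

*Proof of Proposition 4.1.* By the Feynman–Kac formula and Corollary 4.4, the operator $\exp(\Delta_\mu+2K_B)$ has norm at most $C(P,2)$ on $L^\infty$. It is symmetric, so the same bound holds on $L^1(\mu_\varepsilon)$, and by interpolation on $L^2(\mu_\varepsilon)$. The spectral theorem then gives
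$$2\int K_B\,g^2\,d\mu_\varepsilon\le\|\nabla g\|^2+\log C(P,2)\,\|g\|^2.\tag{4.4}$$

For $b\in C_c^\infty$, Bochner's identity and (4.1) give
$$\|\Delta_\mu b\|^2=\|\nabla^2b\|^2+\int\nabla^2U_\varepsilon[\nabla b,\nabla b]\,d\mu_\varepsilon\ge\|\nabla^2b\|^2-\sum_B\int K_B\,\|\nabla b\|_{L^2(B)}^2\,d\mu_\varepsilon.$$
Expand $\nabla b$ in the orthonormal basis of normalized indicators of lattice squares. Apply (4.4) to each component, with the unit square $B$ that contains it. The last sum is then at most $\frac12\|\nabla^2b\|^2+C\|\nabla b\|^2$. This proves the inequality on a core, and hence on $D(\Delta_\mu)$. ∎

**Proposition 4.5 (Poincaré inequality).** *For every $P$ and $L$, we have $\inf_\varepsilon\lambda_\varepsilon>0$.*

*Proof.* Constants may now depend on $L$. Let $T_t=e^{t\Delta_\mu}$. For fixed $\varepsilon$, the Hessian of $U_\varepsilon$ is bounded below, which justifies the semigroup calculations that follow [4].

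*Step 1. Gradient bound.* By (4.1), the derivative of $\varphi(t)$ with respect to $\varphi(0)$ has operator norm at most $\exp\int_0^t\sum_BK_B\,ds$. Corollary 4.4 and the inequalities of Hölder and Cauchy–Schwarz give
$$|\nabla T_tg|^2\le C\,T_t|\nabla g|^2,\qquad0\le t\le1.$$

*Step 2. Log-Harnack inequality.* We use the argument of Röckner and Wang [23]. Let $g$ be smooth, positive, and constant outside a compact set. For $x,y\in E_\varepsilon$, set $x_s=x+s(y-x)$ and $g_s=\log T_{1-s}g$. By Step 1,
$$\frac d{ds}\big[T_sg_s(x_s)\big]=-T_s|\nabla g_s|^2(x_s)+(y-x)\cdot\nabla T_sg_s(x_s)\le C|x-y|^2.$$
Thus $T_1\log g(y)\le\log T_1g(x)+C|x-y|^2$.

Now run (3.1) from two arbitrary points with the same noise. By Lemma 4.3, their expected squared distance at time $1$ is bounded independently of the points. Jensen's inequality gives
$$T_2\log g(y)\le\log T_2g(x)+C_0\qquad\text{for all }x,y\in E_\varepsilon.$$

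*Step 3. Contraction.* Let $\psi$ be continuous with $0\le\psi\le1$, and let $N=2(C_0+1)$. By approximation we may take $g=e^{N\psi}$, which gives
$$N\,T_2\psi(y)\le\log\big(1+e^NT_2\psi(x)\big)+C_0.$$
So either $T_2\psi(x)\ge e^{-N}$ or $T_2\psi(y)\le\frac12$. In both cases, $T_2\psi(y)-T_2\psi(x)\le1-e^{-N}$.

Hence $T_2$ contracts the oscillation of bounded continuous functions by a factor independent of $\varepsilon$. The spectral measure of $-\Delta_\mu$ at any such function of mean zero is therefore supported in a fixed interval $[c,\infty)$ with $c>0$. These functions are dense among functions of mean zero, which completes the proof. ∎

## 5. Proofs of Theorems 1.1, 1.2, and 1.3

*Proof of Theorem 1.1.* We first work on the lattice. Let $F$ have mean zero. By (2.3), $\|X_0f\|_*\le\gamma\|Yf\|_{L^2}$. Since $\|f(t)\|$ is nonincreasing, Proposition 1.6 and (1.3) give
$$\lambda_\varepsilon\|f(1)\|^2\lesssim(1+\gamma)^2\int_0^1\|Yf\|^2\,dt=\frac{(1+\gamma)^2}{2\gamma}\big(\|f(0)\|^2-\|f(1)\|^2\big).$$
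Thus $\|f(1)\|^2\le(1+\tau)^{-1}\|f(0)\|^2$, where $\tau=4c_P\lambda_\varepsilon\min(\gamma,\gamma^{-1})$ and $c_P\le\frac14$ depends only on $P$. Iterating, and using monotonicity between integer times, we find
$$\|f(t)\|\le2\exp\big(-c_P\lambda_\varepsilon\min(\gamma,\gamma^{-1})\,t\big)\,\|F\|.\tag{5.1}$$
By Proposition 4.5, the lattice dynamics satisfies (1.2) uniformly in $\varepsilon$.

By Proposition 2.4, (1.2) passes to the limit for bounded continuous $F,G$ that depend on finitely many coordinates. Such functions are dense in $L^2(\rho)$. ∎

*Proof of Theorem 1.2.* Suppose $\chi_L\le\bar\chi$ for all $L$. By (F3), for each $L$ the lattice susceptibility is at most $2\bar\chi$ once $\varepsilon$ is small. By (F4), $\liminf_{\varepsilon\to0}\lambda_\varepsilon$ is bounded below independently of $L$. The constant $c_P$ in (5.1) does not dep on $L$, so neither does the resulting constant in (1.2).

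Conversely, take $F=u_0=L^{-1}\int u$, which has mean zero and variance $\chi_L$. By (2.3),
$$\frac d{dt}\langle f,u_0\rangle=-\langle f,v_0\rangle=-\langle\partial_{v_0}f,1\rangle.$$
Hence (2.4) gives
$$\operatorname{Cor}_t(u_0,u_0)\ge\chi_L-\Big(\frac{t\chi_L}{2\gamma}\Big)^{1/2}.$$
For $\gamma=1$ and $t=\chi_L/2$, the right side equals $\chi_L/2$. So (1.2) forces $c\chi_L\le2\log4$. ∎

*Proof of Theorem 1.3.* By density, we may assume that $F$ is bounded. Let $t_i\to\infty$, and set $f_i(t)=f(t_i+t)$ for $0\le t\le1$.

The functions $f_i$ are uniformly bounded. By (2.3), for each $\Phi\in\mathcal C$ the functions $t\mapsto\langle f_i(t),\Phi\rangle$ are uniformly Lipschitz. Along a subsequence, $f_i(t)$ therefore converges weakly in $L^2(\rho)$, for every $t$, to a bounded and weakly continuous function $f_\infty(t)$.

By (2.4), $\int_0^1\|Yf_i\|^2\,dt\to0$. So $Yf_\infty=0$, and (2.3) gives $X_0f_\infty=0$. By Proposition 1.7 and weak continuity, $f_\infty(0)$ is constant. Its mean is $\rho(F)$.

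Thus $\rho(F)$ is the only weak limit point of $f(t)$ as $t\to\infty$. This is the assertion of the theorem. ∎

## Appendix A. Proof of the continuum limit

*Proof of Proposition 2.4.* Fix $L$ and $\gamma$.

*Step 1. Existence.* By stationarity and (F3), the drift of each lattice coordinate is bounded in every $L^p$, uniformly in time and $\varepsilon$. Kolmogorov's criterion gives tightness of the coordinates, jointly with the Brownian motions $W_k$. Let $(z,W)$ be a limit point. Then $z(t)$ has law $\rho$, and $W$ is independent of $z(0)$.

To pass to the limit in the nonlinearity, let $N_k=\int{:}P'(u){:}\,e_k$, and let $N_k^\varepsilon$ be its lattice counterpart. Given $\delta>0$, choose a bounded continuous function $\widetilde N$ of finitely many coordinates with $\|N_k-\widetilde N\|_{L^2(\mu)}\le\delta$. By (F3),
$$\limsup_{\varepsilon\to0}\|N_k^\varepsilon-\widetilde N\|_{L^2(\mu_\varepsilon)}\le\delta.\tag{A.1}$$
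By stationarity, replacing either nonlinearity by $\widetilde N$ changes its integral over $[0,t]$ by $O(\delta t)$ in $L^2$. The integral of $\widetilde N$ is a continuous function of the path. Hence $z$ is a Gibbs solution.

*Step 2. Uniqueness.* Let $z$ be any Gibbs solution. Let $Z$ solve (1.1) with $P=0$ and with the same data and noise.

The linear equation preserves $\rho^0$, which is equivalent to $\rho$. By (F1), almost surely ${:}Z^a{:}$ and ${:}P'(u){:}$ belong to $L^1_{\rm loc}(\mathbb R_+;W^{-\beta,\infty})$ for every $\beta>0$.

The linear propagator is a contraction on $H^{1-\beta}\times H^{-\beta}$. Duhamel's formula therefore shows that $w=u-Z$ belongs to $C(\mathbb R_+;H^{1-\beta})$.

For $\beta$ small and $l\le n-1$, multiplication is a bounded multilinear map $W^{-\beta,\infty}\times(H^{1-\beta})^l\to H^{-\beta}$; see [11, 12]. Apply (2.1) to $S_Mu=S_MZ+S_Mw$ and let $M\to\infty$ along a subsequence. For almost every time we obtain
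$${:}P'(u){:}=\sum_{a=0}^{n-1}\frac1{a!}\,P^{(a+1)}(w)\,{:}Z^a{:}.$$
So $w$ solves the fixed point problem by which [12] defines solutions. Its nonlinearity is locally Lipschitz from $H^{1-\beta}$ to $H^{-\beta}$, with a constant that is locally integrable in time. By Grönwall's inequality and Picard iteration, $w$ is a measurable function of $(z(0),W)$.

This proves uniqueness in law, and hence convergence of the full lattice sequence.

*Step 3. The Kolmogorov equation.* Let $F$ be bounded and continuous and depend on finitely many coordinates. Write the lattice identity (2.3) in integrated form, with $\langle f,Y^*Y\Phi\rangle$ in place of $\langle Yf,Y\Phi\rangle$. Every term is a two-time correlation. It converges by Steps 1 and 2, the uniform moment bounds, and (A.1).

Next, let $\Psi$ be a vector field with finitely many nonzero components, each a finite sum of products of functions in $C_c^\infty(0,\infty)$ and $\mathcal C$. On the lattice, (1.3) gives
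$$\Big|\int_0^\infty\langle f,Y^*\Psi\rangle\,dt\Big|\le(2\gamma)^{-1/2}\|F\|\,\|\Psi\|_{L^2}.$$
This inequality passes to the limit in the same way. The Riesz representation theorem then provides $Yf$ and the bound (2.4), and (2.3) follows. Both statements extend to all $F\in L^2(\rho)$ by density. ∎
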